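\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\prt}{\partial}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\vac}{|0\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{\Large\bf An ADE classification of integrable gap probabilities\\ for coupled Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gaussian Hermitian $n\times n$ matrices coupled along an arbitrary connected graph are considered. We determine the graphs for which the joint distribution of the largest eigenvalues satisfies algebraic differential equations of order bounded in $n$. They are the Dynkin diagrams of types $A$, $D$, $E$ and their star--triangle transforms.

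For these graphs we derive an explicit isomonodromic system of Painlev\'e IV type with values in the corresponding Lie algebra. The known case of a chain is type $A$. Three arbitrarily correlated GUE matrices are type $D_4$, and their distribution is also given by a Pfaffian.

For every other graph, including each closed chain of four or more matrices, the least order of an equation tends to infinity with $n$ for almost all couplings.
\end{abstract}

\section{Introduction}

Observing a stationary Dyson process at $m$ times gives $m$ Hermitian $n\times n$ matrices with joint density proportional to
\begin{equation}\label{model}
\exp\Big(-\frac12\sum_{k,l=1}^mJ_{kl}\Tr M_kM_l\Big),
\end{equation}
where $J$ is tridiagonal. The density makes sense for every real positive definite $J$. Given a connected graph $\Gamma$ on $\{1,\dots,m\}$, we call such a $J$ a \emph{coupling on $\Gamma$} if $J_{kl}=0$ for distinct non-adjacent $k,l$. The joint distribution of the largest eigenvalues is the gap probability
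\[
P_n(\xi)=\Pr(M_1\le\xi_1,\dots,M_m\le\xi_m).
\]

For one matrix, $P_n$ is governed by the Painlev\'e IV equation \cite{TW1}. When $\Gamma$ is a chain, it is a Fredholm determinant by the theorem of Eynard and Mehta \cite{EM}. Partial differential equations (PDE) for chains were found by Adler and van Moerbeke \cite{AvM}, Tracy and Widom \cite{TW2} and Wang \cite{Wang}. Rumanov \cite{Rum} obtained a complete system of ``coupled Painlev\'e IV'' equations for two matrices, and proposed extensions to more matrices and to other coupled ensembles. The orders of all these equations are independent of $n$, which is what makes them useful for large matrices.

These derivations use the chain structure. At a branch vertex, the Harish-Chandra/Itzykson--Zuber (HCIZ) formula leaves a Vandermonde determinant in the denominator. Around a cycle, the angular integrals do not separate. To our knowledge, no equations for $P_n$ of order independent of $n$ were known in either situation. Here we find all graphs for which a closed system of bounded order exists, and we write the system down.

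The first step is to identify the gap probability of a branching Dyson process with a quiver matrix integral. Such integrals and their vertex operator form are due to Kharchev et al.\ \cite{KMMMP} and Kostov \cite{Kos}; see also \cite{AK}. Our equations reduce the lowest equations of the Kac--Wakimoto hierarchy \cite{KW}, much as the three-wave system reduces to Painlev\'e IV \cite{JKT}. Opening a triangle with an auxiliary matrix is Kazakov's device for the Potts model \cite{Kaz}. For the converse we count independent critical values of the action. This uses the relation between sums of matrices and representations of star-shaped quivers \cite{Kly,CB}.

The paper is organized as follows. Section \ref{sec:int} gives the quiver integral, and section \ref{sec:res} states the results. The PDE are derived in section \ref{sec:pde} and the Pfaffian formula in section \ref{sec:pf}. Section \ref{sec:class} proves the classification, using two lemmas proved in the appendices. Section \ref{sec:concl} contains the conclusions.

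\section{Matrix integral}\label{sec:int}

For $\zeta>0$, the substitution $M_k=\zeta(\xi_k-Y_k)$ gives
\begin{equation}\label{cone}
P_n(\zeta\xi)=\text{const}\cdot\zeta^{mn^2}I(\zeta^2),\qquad I(\lambda)=\int_{Y_1,\dots,Y_m\ge0}e^{-\lambda S(Y)}dY,
\end{equation}
with $S(Y)=\frac12\sum J_{kl}\Tr(\xi_k-Y_k)(\xi_l-Y_l)$.

A second representation is available for stars. A \emph{star} is a tree with a center $0$ and several arms. The $k$-th arm has vertices $(k,1),\dots,(k,r_k)$, numbered outwards. Choose times $0<t_{k,1}<\dots<t_{k,r_k}$ and put
\[
M_0=H,\qquad M_{k,j}=H+B_k(t_{k,j}).
\]
Here $H$ has density proportional to $e^{-\Tr H^2/2}$, and the $B_k$ are independent Hermitian Brownian motions with $B_k(1)$ distributed as $H$. We require $M_{k,j}\le\xi_{k,j}$ and $H\le s$. If $s=\infty$, the center is called \emph{hidden}.

Let $\kappa_{k,j}=1/t_{k,j}$ and $\eta_{k,j}=\kappa_{k,j}\xi_{k,j}$, both taken to be zero for $j=r_k+1$. Set
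\begin{equation}\label{Tx}
\begin{aligned}
T_0&=1+\sum_k\kappa_{k,1},& T_{k,j}&=\kappa_{k,j+1}-\kappa_{k,j},\\
x_0&=\sum_k\eta_{k,1},& x_{k,j}&=\eta_{k,j+1}-\eta_{k,j}.
\end{aligned}
\end{equation}
Attach $\nu_v$ variables $z_{v,i}$ to each vertex $v$. With $\Delta$ the Vandermonde determinant and the edges directed outwards, define
\begin{equation}\label{tau}
\tau_\nu=\frac1{\prod_v\nu_v!}\int\frac{\prod_v\Delta(z_v)^2}{\prod_{u\to v}\prod_{i,j}(z_{u,i}-z_{v,j})}\prod_{v,i}d\mu_v(z_{v,i}),
\end{equation}
where $d\mu_v=e^{-T_vz^2/2+x_vz}dz$. We put $\tau_\nu=0$ if some $\nu_v<0$. The central variables $h_i=z_{0,i}$ run over $(-\infty,s]$ and are integrated last. The variables on an arm run upwards along vertical lines. The first line lies to the left of all $h_i$, and each further line lies to the left of the preceding one.

\begin{lemma}\label{lem:quiver}
The integral \eqref{tau}, with any polynomial inserted, converges locally uniformly for all complex $x_v$. For the values \eqref{Tx} and $d=(n,\dots,n)$, the gap probability of the star is a nonzero multiple of $\tau_d$. The factor is independent of $\xi$ and $s$.
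\end{lemma}

\begin{proof}
Fix an arm and drop the index $k$. The integral over the arm is an entire function $\Phi(h)$. The integrand of $\Delta(h)\Phi(h)$ contains one Cauchy--Vandermonde determinant for each edge. Expanding these determinants gives a finite sum of products of integrals over disjoint chains of variables, with at most one chain starting at each $h_i$. In a chain starting at $h_i$, put the $j$-th line at $\operatorname{Re}h_i-j$. For $|\operatorname{Im}h_i|\le1$ this gives
\[
|\Delta(h)\Phi(h)|\le C\prod_i\exp\big(\kappa_1(\operatorname{Re}h_i)^2/2+C|h_i|\big).
\]
For real $h$, a bound of the same form holds for $\Phi$. Indeed, apply the maximum principle to $w\mapsto\Phi(h+w(1,2,\dots))$ on a circle of radius at most $1/\nu_0$, chosen at a fixed distance from the zeros of $\Delta$. Since $T_0>\sum_k\kappa_{k,1}$, the central integral converges.

The eigenvalues of Hermitian Brownian motion have transition density $\Delta(y)\det[p_t(h_i,y_j)]/\Delta(h)$, where $p_t$ is the heat kernel. By Andr\'eief's identity, the probability of the constraints on the arm, given $H$, is $\det[f_j(h_i)]/\Delta(h)$. Here, for a scalar Brownian motion $b$,
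\[
f_j(h)=\mathbb E\big[(h+b(t_r))^j;\ h+b(t_l)\le\xi_l\text{ for all }l\big],\qquad 0\le j<n.
\]
Let $G_l(z)=e^{\kappa_l(z-\xi_l)^2/2}$ and $G_{r+1}=1$. If $g$ has polynomial growth and $f=p_{t_l}*g$, then
\[
G_l(z)f(z)=\int e^{\kappa_l(z-\xi_l)(y-\xi_l)}p_{t_l}(\xi_l,y)g(y)\,dy.
\]
Restricting this Laplace transform to $y\le\xi_l$ is a Cauchy projection:
\[
p_{t_l}*(1_{\le\xi_l}\,g)(h)=\frac1{G_l(h)}\int_{\operatorname{Re}z=c<\operatorname{Re}h}\frac{G_l(z)f(z)}{h-z}\frac{dz}{2\pi i}.
\]
Applying it for $l=r,\dots,1$, we obtain
\[
f_j(z_0)=\frac1{G_1(z_0)}\int\phi_j(z_r)\prod_{l=1}^r\frac{G_l(z_l)/G_{l+1}(z_l)}{z_{l-1}-z_l}\frac{dz_l}{2\pi i},
\]
with $\phi_j$ a monic polynomial of degree $j$. The Andr\'eief and Cauchy identities turn $\det[f_j(h_i)]/\Delta(h)$ into the part of \eqref{tau} belonging to the arm, times $\prod_iG_1(h_i)^{-1}$. The constants $\kappa_l\xi_l^2/2$ in the exponents cancel telescopically. It remains to multiply over the arms and integrate against $\Delta(h)^2\prod_ie^{-h_i^2/2}$.
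\end{proof}

\section{Description of the results}\label{sec:res}

For an analytic function $f(\zeta)$, let $\ord f$ be the least $r$ for which $\zeta,f,f',\dots,f^{(r)}$ satisfy a nontrivial polynomial equation over $\C$. Equivalently, it is the transcendence degree of $\C(\zeta,f,f',\dots)$ over $\C(\zeta)$. Let $\ord_n(J,\xi)$ be the order of $\zeta\mapsto P_n(\zeta\xi)$. The degree and coefficients of the equation may depend on $n$, $J$ and $\xi$ in any way.

We say that $\Gamma$ is \emph{of Dynkin type} in the following two cases:
\begin{itemize}
\item $\Gamma$ is a Dynkin diagram of type $A$, $D$ or $E$;
\item $\Gamma$ is obtained from a diagram of type $D$ or $E$ by deleting the branch vertex and joining its three neighbors in a triangle.
\end{itemize}
In both cases $\g$ denotes the simple Lie algebra of the diagram.

\begin{theorem}\label{thm:class}
Let $\Gamma$ be a connected graph.

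(i) If $\Gamma$ is of Dynkin type, then $\ord_n(J,\xi)\le2\dim\g+1$ for all $n$, all couplings $J$ on $\Gamma$ and all $\xi$.

(ii) Otherwise $\ord_n(J,\xi)\to\infty$ as $n\to\infty$, for Lebesgue almost every $(J,\xi)$.
\end{theorem}

Part (ii) excludes closed systems of PDE like those of \cite{TW2,Rum}. Under such a system, the partial derivatives of $P_n$ generate a field of bounded transcendence degree over $\C(\xi)$, and this bounds the order on almost every ray.

Part (i) comes from an explicit system. Suppose that the star is a Dynkin diagram; a chain is a star with at most two arms. Let $\h\subset\g$ be a Cartan subalgebra, with simple roots $\alpha_v$ and Chevalley root vectors $E_\alpha$. Identify $\h$ with $\h^*$ by the invariant form with $(\alpha,\alpha)=2$. Identify $\nu$ with $\sum\nu_v\alpha_v$, and define $T,x\in\h$ by $(\alpha_v,T)=T_v$ and $(\alpha_v,x)=x_v$. For $a\in\h$, let $\prt_a$ be the derivative in $x$ in the direction $a$.

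\begin{theorem}\label{thm:pde}
There are signs, depending only on $\alpha$ and $n$, such that the $\g$-valued functions
\[
q=\sum_{\text{\rm roots }\alpha}\pm\frac{\tau_{d+\alpha}}{\tau_d}E_\alpha,\qquad R=\prt_s\big(q+\nabla_x\ln\tau_d\big)
\]
satisfy, for all $a,b\in\h$,
\begin{gather}
\prt_a\prt_b\ln\tau_d=-\tfrac12([a,q],[b,q]),\label{e1}\\
\prt_a\prt_s\ln\tau_d=(a,R),\qquad\prt_s^2\ln\tau_d=-(T,R),\label{e2}\\
[T,\prt_aq]=\big[[a,q],[T,q]-x\big]-[a,R],\qquad[T,\prt_sq]=[T,R],\label{e3}\\
\prt_aR=\big[sa+[a,q],R\big],\qquad\prt_sR=\big[x-sT-[T,q],R\big].\label{e4}
\end{gather}
For a hidden center, put $R=0$ and omit \eqref{e2}, \eqref{e4} and the equation for $\prt_sq$. No root vanishes on $T$, so the system determines all first derivatives of $q$ and $R$.
\end{theorem}

The size $n$ does not occur in these equations. Equations \eqref{e3} and \eqref{e4} say that $\prt_z-L$ commutes with $\prt_a-za-[a,q]$ and with $\prt_s+R/(z-s)$, where
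\[
L(z)=x-zT-[T,q]+\frac R{z-s}.
\]
For $\g=\mathfrak{sl}_2$ this is the linear problem of Painlev\'e IV. The two matrices of \cite{Rum} correspond to $A_2$, or to $A_3$ with a hidden center.

The simplest graph with a cycle is the triangle, with $\g=\mathfrak{so}_8$. In this case the probability reduces to integrals over matrices of sizes one and two. Let $M_1,M_2,M_3$ be jointly Gaussian GUE matrices with any real correlation matrix $C=(c_{kl})$, possibly singular. In the nonsingular case this is \eqref{model} with $J=C^{-1}$.

Put $Y_k=\xi_k-M_k$, and write $\langle f\rangle^{(p)}=\mathbb E[f;\,Y_1,Y_2,Y_3\ge0]$ for matrices of size $p$. For a $2\times2$ matrix with eigenvalues $y_1,y_2$, let $s_{ij}=(y_1^iy_2^j-y_1^jy_2^i)/(y_2-y_1)$. With $N=\lceil n/2\rceil$ and $N'=\lfloor n/2\rfloor$, define
\[
\Omega_{ij}=\big\langle s_{ij}(Y_1)(\det Y_2\det Y_3)^{N-1}\big\rangle^{(2)},\qquad0\le i,j<n.
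\]
For odd $n$, add the border $\Omega_{in}=-\Omega_{ni}=\langle Y_1^i(Y_2Y_3)^{N-1}\rangle^{(1)}$.

\begin{theorem}\label{thm:pf}
With a nonzero constant $\gamma_n$ depending only on $n$,
\[
\Pf\Omega=\gamma_n\,(c_{12}c_{13})^{\binom{N'}2}\big[(c_{12}-c_{13}c_{23})(c_{13}-c_{12}c_{23})\big]^{\binom N2}P_n(\xi).
\]
\end{theorem}

If all three couplings $J_{kl}$ are nonzero, the matrices can be labeled so that the prefactor does not vanish. The singular case $c_{23}=0$, $c_{12}=c_{13}=1/\sqrt2$ gives the joint law of the largest eigenvalues of $A$, $B$ and $A+B$ for independent GUE matrices $A$ and $B$.

\section{System of PDE from the basic representation}\label{sec:pde}

We use the Frenkel--Kac construction \cite{FK} of the basic representation of the affine algebra
\[
[X(k),X'(l)]=[X,X'](k+l)+k(X,X')\delta_{k+l,0},\qquad X,X'\in\g.
\]
The space is spanned by products of operators $a(-k)$, with $a\in\h$ and $k\ge1$, applied to vectors $|\beta\rangle$ with $\beta$ in the root lattice. The vector $|\beta\rangle$ has degree $(\beta,\beta)/2$, and $X(-k)$ raises the degree by $k$. We have $X(k)\vac=0$ for $k\ge0$. The map $X\mapsto X(-1)\vac$ identifies $\g$ with the part of degree one and sends $E_\alpha$ to $\pm|\alpha\rangle$.

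For roots $\beta_i$, the fields $X[z]=\sum X(k)z^{-k-1}$ satisfy
\begin{multline}\label{FK}
E_{\beta_1}[z_1]\cdots E_{\beta_p}[z_p]\,|-d\rangle\\
=\pm\prod_{i<j}(z_i-z_j)^{(\beta_i,\beta_j)}\prod_iz_i^{-(\beta_i,d)}\exp\Big(\sum_{k\ge1}\frac{p_k(-k)}k\Big)\Big|\sum\beta_i-d\Big\rangle,
\end{multline}
where $p_k=\sum_i\beta_iz_i^k$ and poles are expanded in $|z_1|>|z_2|>\cdots$.

Order the vertices of the star, with the center first. Let $\langle f\rangle_\nu$ be the integral \eqref{tau} with $f$ inserted, and assign the root $\alpha_v$ to each variable $z_{v,i}$. With the signs prescribed by \eqref{FK} for this order, put
\[
\psi=\sum_\nu\pm\Big\langle\exp\sum_{k\ge1}\frac{p_k(-k)}k\Big\rangle_\nu|\nu-d\rangle.
\]
Since the root lattice is positive definite, only finitely many $\nu$ contribute in each degree. The vacuum coefficient is $\psi_0=\pm\tau_d$. When it is nonzero, write
\[
\psi/\psi_0=\vac+Q(-1)\vac+\Psi_2+\cdots,\qquad Q\in\g,\quad\deg\Psi_2=2.
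\]
A dot will denote the derivative with respect to the mass of an atom added to $\mu_0$ at $s$.

\begin{lemma}\label{lem:orbit}
Let the $\mu_v$ be any complex measures with finite moments. Assume that the supports at adjacent vertices are at positive distance, counting $s$ as a point of the support of $\mu_0$. If $\psi_0\ne0$, then for some $W\in\g$,
\begin{equation}\label{orbit}
\Psi_2=\big(\tfrac12Q(-1)^2+W(-2)\big)\vac,\qquad
\dot\Psi_2=\big(s\dot Q(-2)+Q(-1)\dot Q(-1)\big)\vac.
\end{equation}
\end{lemma}

\begin{proof}
First let $d\mu_v=w_v(z)dz$ on concentric circles of decreasing radii, where the $w_v$ are Laurent polynomials and $s$ lies on the first circle. By \eqref{FK},
\[
\psi=\prod_v\exp\Big(\oint w_v(z)z^{(\alpha_v,d)}E_{\alpha_v}[z]\,dz\Big)|-d\rangle,\qquad
\dot\psi=s^{(\alpha_0,d)}E_{\alpha_0}[s]\psi.
\]
The vector $|-d\rangle$ has extremal weight, so $\psi$ lies in the orbit of $\C^*\vac$ under the affine Kac--Moody group. By the Birkhoff decomposition \cite{PK}, a vector of this orbit with $\psi_0\neq0$ has the form $\psi_0\mathcal Y\vac$. Here $\mathcal Y$ is a finite product of operators $\exp X(-k)$, with $k\ge1$ and $X$ conjugate to a root vector. The Campbell--Hausdorff formula gives the first identity.

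Conjugation by $\mathcal Y$ takes a field $X[s]$ to another such field plus a scalar. Hence, for some $X\in\g$,
\[
(\psi/\psi_0)^{\displaystyle\cdot}=\mathcal Y\,X[s]\vac=\mathcal Y\big(X(-1)+sX(-2)+\cdots\big)\vac.
\]
Degree one gives $X=\dot Q$, and degree two gives the second identity.

To pass to general measures, read the first identity modulo $\g(-2)\vac$ and multiply both identities by a high power of $\psi_0$. They become polynomial relations among the coordinates of $\psi$ and $\dot\psi$, valid also when $\psi_0=0$. Each relation is a finite sum $\sum_\nu\int\rho_\nu\,d\mu^{\otimes\nu}=0$. The function $\rho_\nu$ is rational in $z$ and $s$, is independent of the measures, and may be symmetrized in the variables of each vertex.

Rescaling the $w_v$ separates the different $\nu$. Polarization then shows that all Fourier coefficients of $\rho_\nu$ on the product of circles vanish. Thus $\rho_\nu\equiv0$, and the relations hold for all the measures in the statement.
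\end{proof}

\begin{proof}[Proof of theorem \ref{thm:pde}]
Restrict the central variables to $[-K,s]$, fix the vertical lines to the left of $-K$, and let $K\to\infty$. By lemma \ref{lem:quiver}, the identities \eqref{orbit} hold for our integrals. Moreover, the dot may be replaced by $\prt_s$, which is a scalar multiple of it.

Both $\prt_a$ and $a(1)$ insert $(a,p_1)$ into the integrals, so $\prt_a\psi=a(1)\psi$. In degree zero this gives $\prt_a\ln\tau_d=(a,Q)$. Therefore $Q=q+\nabla_x\ln\tau_d$ and $R=\prt_sQ$. In degree one it gives
\[
\prt_aQ=a(1)\Psi_2-(a,Q)Q.
\]
Under our identification of degree one with $\g$, the commutation relations give
\begin{gather*}
a(1)X(-2)\vac=[a,X],\\
a(1)X(-1)X'(-1)\vac=[[a,X],X']+(a,X)X'+(a,X')X.
\end{gather*}
Insert \eqref{orbit} into the formula for $\prt_aQ$ and into its $s$-derivative. The result is
\begin{equation}\label{wave}
\prt_aQ=[a,W']+\tfrac12[[a,q],q],\qquad\prt_aR=\big[sa+[a,q],R\big],
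\end{equation}
where $W'=W+\frac12[q,Q-q]$ does not depend on $a$. Pairing the first equation with $b$ gives \eqref{e1}. Eliminating $W'$ between the directions $a$ and $T$ gives
\begin{equation}\label{wave2}
[T,\prt_aQ]-[a,\prt_TQ]=\big[[a,q],[T,q]\big].
\end{equation}

A common translation of all integration variables in \eqref{tau} shows that $(\prt_s+\prt_T)\tau_\nu=(x,\nu)\tau_\nu$. Consequently \eqref{e2} holds, and
\[
\prt_TQ=[x,q]+d-R,\qquad(\prt_s+\prt_T)R=[x,R].
\]
Together with \eqref{wave} and \eqref{wave2}, these give \eqref{e3} and \eqref{e4}. For a hidden center the same computation applies with all $s$-derivatives omitted.

It remains to check that no root vanishes on $T$. For a positive root $\nu$, with $\nu_{k,0}=\nu_0$,
\[
(\nu,T)=\nu_0+\sum_{k,j}\kappa_{k,j}(\nu_{k,j-1}-\nu_{k,j}).
\]
Suppose $\nu_0>0$. The reflections of the $k$-th arm keep the root positive, and they permute the differences $\nu_{k,j-1}-\nu_{k,j}$ together with $\nu_{k,r_k}$. So all these numbers are nonnegative, and $(\nu,T)>0$. If $\nu_0=0$, then $(\nu,T)<0$ because every $T_{k,j}$ is negative.
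\end{proof}

\section{Pfaffian formula for three coupled matrices}\label{sec:pf}

\begin{proof}[Proof of theorem \ref{thm:pf}]
Both sides are analytic for positive definite $C$ and continuous up to singular $C$. We may therefore assume that all off-diagonal entries of $J=C^{-1}$ are negative. Then $J_{kl}=D_k\delta_{kl}-v_kv_l$ with $D_k,v_k>0$. Below, $\doteq$ means equality up to a nonzero factor depending only on $n$.

Put $a=J\xi$ and
\[
Z_n=\int_{Y_k\ge0}e^{-\frac12\sum J_{kl}\Tr Y_kY_l+\sum a_k\Tr Y_k}dY,\qquad
g^{(k)}_j(h)=\int_0^\infty y^je^{-D_ky^2/2+(a_k+v_kh)y}dy.
\]
Write $\exp\frac12\Tr(\sum v_kY_k)^2$ as the average of $\exp\Tr H\sum v_kY_k$ over a GUE matrix $H$. The HCIZ formula gives
\begin{equation}\label{three}
Z_n\doteq(v_1v_2v_3)^{-\binom n2}\int\frac{\prod_{k=1}^3\det[g_j^{(k)}(h_i)]}{\Delta(h)}\prod_ie^{-h_i^2/2}dh_i,
\end{equation}
where $0\le j<n$. For each $k$, integration by parts gives $(a+vh)g_j=Dg_{j+1}-jg_{j-1}$ for $j\ge1$. Let $p=\binom N2$ and $p'=\binom{N'}2$. Column operations, proceeding outwards from the columns $N-1$ and $N$, yield
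\[
\det[g_j(h_i)]\doteq v^{p+p'}D^{-p'}\,\mathcal D,\qquad
\mathcal D=\det\big[h_i^jg_{N-1}(h_i)\ (j<N),\ \ h_i^jg_N(h_i)\ (j<N')\big].
\]
Set $K(h,h')=g_{N-1}(h)g_N(h')-g_N(h)g_{N-1}(h')$. For even $n$, Okada's identity \cite{Oka}, which holds for arbitrary values of the functions $g$, states that
\[
\frac{\mathcal D^{(2)}\mathcal D^{(3)}}{\Delta(h)}=\pm\Pf\left[\frac{K^{(2)}(h_i,h_j)K^{(3)}(h_i,h_j)}{h_j-h_i}\right].
\]
For odd $n$ it holds with the border $g^{(2)}_{N-1}(h_i)g^{(3)}_{N-1}(h_i)$. To see this, add a point at which $(g_{N-1},g_N)=(0,1)$ and send it to infinity.

Now \eqref{three} is the integral of one determinant times a Pfaffian. By de Bruijn's formula \cite{dB}, this integral is a constant times the Pfaffian with entries
\[
\iint g_i^{(1)}(h)g_j^{(1)}(h')\frac{K^{(2)}(h,h')K^{(3)}(h,h')}{h'-h}e^{-(h^2+h'^2)/2}dh\,dh',
\]
bordered for odd $n$ by $\int g_i^{(1)}g^{(2)}_{N-1}g^{(3)}_{N-1}e^{-h^2/2}dh$.

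Reverse the derivation of \eqref{three} for size two. Up to a common numerical factor, each entry is $v_1v_2v_3$ times the integral $Z_2$ with $s_{ij}(Y_1)(\det Y_2\det Y_3)^{N-1}$ inserted. Likewise the border is $Z_1$ with $Y_1^i(Y_2Y_3)^{N-1}$ inserted. We have
\[
P_n\doteq(\det J)^{n^2/2}e^{-n\,\xi\cdot J\xi/2}Z_n,\qquad\binom n2-N'=2(p+p').
\]
Collecting the factors gives
\[
P_n\doteq(\det J)^{2(p+p')}(J_{12}J_{13})^{-p-p'}(D_2D_3)^{-p'}\Pf\Omega.
\]
Finally $J_{13}D_2=-c_{13}\det J$ and $J_{12}=-(c_{12}-c_{13}c_{23})\det J$, and the same holds with $2$ and $3$ exchanged. Substitution gives the theorem.
\end{proof}

\section{Classification of the coupling graphs}\label{sec:class}

\begin{lemma}\label{lem:generic}
Let $f(\zeta;p)$ be real analytic in $\zeta>0$ and in a parameter $p$ from a connected open set. Suppose $\ord f(\cdot\,;p)\le r$ on a set of parameters of positive measure. Then this bound holds for all $p$. It also holds on the closure of the family in $C^\infty(0,\infty)$, at every analytic member of that closure.
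\end{lemma}

\begin{proof}
Let $\mathcal W_k$ be the Wronskian of all monomials of degree at most $k$ in $\zeta,f,\dots,f^{(r)}$. For analytic $f$, we have $\ord f\le r$ exactly when some $\mathcal W_k$ vanishes identically in $\zeta$. One $k$ works on a set of parameters of positive measure. By analyticity it works for all parameters, and the identity $\mathcal W_k=0$ passes to limits.
\end{proof}

Let $\ord_n\Gamma$ be the supremum of $\ord_n(J,\xi)$ over couplings on $\Gamma$ and endpoints $\xi$. By lemma \ref{lem:generic}, it is attained almost everywhere. It also bounds the order for every marginal of the model, obtained by sending some $\xi_k$ to $\infty$. The same is true for limits of these marginals with nonsingular limiting covariance. In both cases the Gaussian integrals converge locally uniformly for $|\arg\zeta|<\pi/4$, so the lemma applies.

\begin{proof}[Proof of theorem \ref{thm:class}(i)]
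Take the star model of the Dynkin diagram, with hidden center if $\Gamma$ contains a triangle. Integrating out the center couples only its three neighbors, so this is a model on $\Gamma$.

Along a ray, $x$ and $s$ are linear in $\zeta$. By lemma \ref{lem:quiver} and theorem \ref{thm:pde}, the field generated over $\C(\zeta)$ by $P_n$, $dP_n/d\zeta$ and the coordinates of $q$ and $R$ is closed under differentiation. It has at most $2\dim\g+1$ generators.

Multiplying the matrices by positive constants only changes $\xi$. The times and these constants can be recovered from the covariance. Their number is $m$ plus the number of edges of $\Gamma$, which is the dimension of the convex set of couplings. So we obtain an open set of couplings, and lemma \ref{lem:generic} completes the proof.
\end{proof}

For the converse, consider the integral $I(\lambda)$ in \eqref{cone} for any real action
\[
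S(Y)=\frac12\sum J_{kl}\Tr Y_kY_l-\sum a_k\Tr Y_k+c
\]
whose quadratic part is positive on the nonzero points of the cone $Y_k\ge0$. For the action in \eqref{cone}, $\ord I=\ord_n(J,\xi)$. Changing $c$ changes $\ord I$ by at most one.

Put $\Pi_k=\sum_lJ_{kl}Y_l-a_k$. A \emph{critical point} is a point of the cone with $\Pi_kY_k=0$ for all $k$. A critical value is \emph{simple} if the following hold:
\begin{enumerate}
\item[(a)] the critical points with this value form one orbit under simultaneous unitary conjugation;
\item[(b)] at these points every $Y_k+\Pi_k$ is invertible;
\item[(c)] every Hermitian first-order deformation of such a point which preserves the equations $\Pi_kY_k=0$ is an infinitesimal conjugation.
\end{enumerate}

\begin{lemma}\label{lem:exp}
The order of $I$ is at least the dimension over $\Q$ of the span of the simple critical values.
\end{lemma}

\begin{lemma}\label{lem:five}
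For each of the following five families, the supremum of $\ord_n$ over the family tends to infinity with $n$:
\begin{itemize}
\item the star models with hidden center and arm lengths $(1,1,1,1)$, $(2,2,2)$, $(1,3,3)$ or $(1,2,5)$;
\item the models on the cycle of length four.
\end{itemize}
\end{lemma}

These four stars are the affine diagrams $\widehat D_4$, $\widehat E_6$, $\widehat E_7$, $\widehat E_8$. Lemma \ref{lem:exp} is proved in Appendix A, and lemma \ref{lem:five} in Appendices B and C.

\begin{proof}[Proof of theorem \ref{thm:class}(ii)]
It suffices to obtain one of the five families from models on $\Gamma$ by taking marginals and limits. Since couplings may vanish, we may pass to subgraphs.

Suppose $\Gamma$ contains a cycle of length at least four. Every model on a cycle is a marginal of a model on the next longer cycle. Indeed, to subdivide an edge $ij$ of weight $w$, add a vertex $v$ with $J_{vv}=J_{vi}=1$ and $J_{vj}=-w$, set $J_{ij}=0$, and increase $J_{ii}$ and $J_{jj}$ by $1$ and $w^2$. So we obtain the four-cycle. If $\Gamma$ has a vertex of degree at least four, we obtain $\widehat D_4$ by integrating out that vertex.

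In the remaining case, all degrees are at most three, and the only cycles are vertex-disjoint triangles. Replace the edges of each triangle by a new vertex joined to its three corners. This gives a tree $\Gamma'$ in which every vertex of degree at most two belongs to $\Gamma$. Since $\Gamma$ is not of Dynkin type, $\Gamma'$ is not a Dynkin diagram.

Place $H$ at a branch vertex of $\Gamma'$, and attach independent Brownian increments of arbitrary positive durations to the edges. Integrating out the new vertices gives a model on $\Gamma$. If $\Gamma'$ has at least two branch vertices, it has at least four leaves. Keep four leaves, and let the durations of all edges not ending at a leaf tend to zero. This gives $\widehat D_4$. Otherwise $\Gamma'$ is a three-armed star which is not Dynkin. It therefore contains $\widehat E_6$, $\widehat E_7$ or $\widehat E_8$ with the same center.
\end{proof}

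\section{Conclusions}\label{sec:concl}

The Painlev\'e IV theory of coupled Gaussian matrices extends beyond chains, and it extends exactly to the graphs of Dynkin type. For these graphs the roots of $\g$ index a closed set of auxiliary functions. For the minimal remaining models, the action has irreducible critical points of unbounded size, with rationally independent critical values. In particular, a closed chain of three matrices has bounded order, while a generic longer closed chain does not.

The converse concerns generic couplings and closed systems. It does not exclude special couplings of bounded order, or a single underdetermined PDE in several endpoints. The edge scaling limits of theorems \ref{thm:pde} and \ref{thm:pf}, which should describe branching Airy processes, are not treated here.

\section*{Appendix A}

We prove lemma \ref{lem:exp}. Its last step is a form of the exponential torus argument of differential Galois theory \cite{vdPS}.

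\emph{Asymptotic expansion.} For complex $n\times n$ matrices, the map $Z\mapsto ZZ^*$ sends Lebesgue measure to a constant multiple of Lebesgue measure on the cone. Hence $I(\lambda)=\text{const}\int e^{-\lambda F(Z)}dZ$, where $F(Z)=S(Z_1Z_1^*,\dots,Z_mZ_m^*)$.

The quartic polynomial $F$ satisfies $F\ge0$ and $|\nabla F|\ge c|Z|^3$ outside a ball. Split off that region by a smooth cutoff and integrate by parts repeatedly. Its contribution extends smoothly to $\operatorname{Re}\lambda\ge0$, $\lambda\ne0$, and decays faster than any power of $\lambda$, together with all derivatives.

The remaining amplitude has compact support. The theorem on oscillatory integrals with analytic phase \cite[Chapters 6--7]{AGV} gives
\[
I(-i\omega)\sim f=\sum_\sigma f_\sigma,\qquad f_\sigma=e^{i\omega\sigma}\varphi_\sigma(\omega),\qquad\omega\to+\infty.
\]
The sum is over the finitely many critical values. Each $\varphi_\sigma$ is a formal series in $\omega^{-1/p}$, for some integer $p$, with coefficients polynomial in $\ln\omega$. Such expansions are unique. The derivatives of $I$ have expansions of the same kind, so the expansion can be differentiated. Thus $f$ satisfies every algebraic differential equation satisfied by $I(-i\omega)$.

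\emph{Simple values occur.} The critical equations of $F$ are $\Pi_kZ_k=0$. For a simple value $\sigma$, the critical set is, by (a), one orbit of the connected group $U(n)\times U(n)^m$.

Let $\delta Z$ lie in the kernel of the Hessian. By (c), after subtracting a vector tangent to the orbit we may assume $\delta Y=0$. Then $\Pi_k\delta Z_k=0$. By (b), $\ker\Pi_k$ is the range of $Z_k$, so $\delta Z_k=Z_kX_k$. Since $Z_k(X_k+X_k^*)Z_k^*=0$, we can choose $X_k$ skew-Hermitian. So $\delta Z$ is tangent to the orbit. The Hessian is therefore transversally nondegenerate, with constant signature, and stationary phase gives $\varphi_\sigma\ne0$.

\emph{The order.} Let $\Lambda$ be the group generated by the $\sigma$ with $\varphi_\sigma\ne0$. The formal exponential sums with exponents in $\Lambda$ form an integral domain. Let $\mathcal F$ be its field of fractions. A homomorphism $c:\Lambda\to\mathbb Z$ defines a derivation $D_c$ of $\mathcal F$, which multiplies a term with exponent $\sigma$ by $c(\sigma)$. It vanishes on $\C(\omega)$ and commutes with $d/d\omega$.

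Suppose $\operatorname{rank}\Lambda>\ord I$. The field $\C(\omega,f,f',\dots)$ has transcendence degree at most $\ord I$ over $\C(\omega)$. So, for a basis $c_j$ of $\operatorname{Hom}(\Lambda,\mathbb Z)$, some nontrivial combination $\sum b_jD_{c_j}$ with $b_j\in\mathcal F$ vanishes on this field:
\[
\sum_\sigma\Big(\sum_jb_jc_j(\sigma)\Big)f_\sigma^{(k)}=0,\qquad k\ge0.
\]
Since $f_\sigma^{(k)}/f_\sigma=(i\sigma)^k+O(\omega^{-1})$, the Wronskian of the nonzero $f_\sigma$ does not vanish. Hence $\sum_jb_jc_j(\sigma)=0$ on generators of $\Lambda$, and all $b_j$ are zero. This contradiction proves the lemma.

\section*{Appendix B}

We prove lemma \ref{lem:five} for the four stars. Given $N$, we find parameters for which there are $N$ rationally independent simple critical values for all large $n$.

\emph{Critical values.} Put $M_v=\xi_v-Y_v$. On each arm, with the index $k$ suppressed, let
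\[
V_j=\frac{M_j-M_{j-1}}{t_j-t_{j-1}},\qquad M_0=H,\quad t_0=0,\quad V_{r+1}=0.
\]
The action is $\frac12\Tr H^2+\frac12\sum_{k,j}(t_{k,j}-t_{k,j-1})\Tr V_{k,j}^2$, minimized over the hidden matrix $H$. Thus
\[
H=\sum_kV_{k,1},\qquad\Pi_j=V_{j+1}-V_j.
\]
At a critical point, $\Pi_j$ commutes with $M_j$. Hence
\[
[V_j,M_j]=[V_{j+1},M_j]=[V_{j+1},M_{j+1}]=\dots=0.
\]
The joint eigenvalues of $M_j$ and $V_j$ therefore describe $n$ line segments over $[t_{j-1},t_j]$.

On the range of $Y_j$ we have $V_{j+1}=V_j$. So a segment continues straight unless it meets the marked point $(t_j,\xi_j)$, and after $t_r$ all lines are horizontal. Cut the lines at the marked points. Each piece is a horizontal ray, or joins two marked points, or joins $(0,h)$ to a marked point, where $h$ is an eigenvalue of $H$.

Let $h$ have multiplicity $\ell_0$, and let $\ell_v$ pieces join $(0,h)$ to the marked point $v$. Taking the trace of $H=\sum V_{k,1}$ on this eigenspace gives $\ell_0h=\sum\ell_v\kappa_v(\xi_v-h)$. In particular, different eigenvalues have non-proportional vectors $\ell$. The eigenvalue and its pieces contribute
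\[
S_\ell=\frac12\sum_v\ell_v\kappa_v\xi_v^2-\frac{\big(\sum_v\ell_v\kappa_v\xi_v\big)^2}{2\big(\ell_0+\sum_v\ell_v\kappa_v\big)}
\]
to the action. Every critical value thus has the form
\begin{equation}\label{values}
\sum_hS_{\ell(h)}+\sum\frac{(\xi_v-\xi_u)^2}{2(t_v-t_u)},
\end{equation}
where the second sum is over the pieces joining two marked points.

\emph{Stable flags.} Consider quiver representations $F_{k,1}\to\dots\to F_{k,r_k}\to U$ of the same affine diagram. Here the arms are numbered from their tips. Let $\beta_{k,j}$ and $\beta_0$ be the dimensions. Up to a positive factor, the defect of a representation is
\[
\sum_{k,j}\frac{\beta_{k,j}}{r_k+1}-\beta_0.
\]
We use the following facts about affine quivers \cite{DR}. The indecomposable preprojective representations have unbounded dimensions, and their defects are negative and bounded. Every indecomposable subrepresentation of one of them is again preprojective. Their dimension vectors satisfy
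\begin{equation}\label{tits}
\sum_v\beta_v^2-\sum_{\text{edges }uv}\beta_u\beta_v=1.
\end{equation}

Put $v_{k,j}(h)=\kappa_{k,j}(\xi_{k,j}-h)$, with $v_{k,r_k+1}=0$, and
\[
\theta_h(\beta)=\sum_{k,j}\big(v_{k,j}(h)-v_{k,j+1}(h)\big)\beta_{k,j}-h\beta_0.
\]
The coefficient of $-h$ here is a linear form in $\beta$ with positive coefficients. Call the zero of $h\mapsto\theta_h(\beta)$ the \emph{slope} of $\beta$. A representation is \emph{stable} if all its proper nonzero subrepresentations have smaller slope.

Start with $t_{k,j}=3^j$ and $\xi_{k,j}=1+3^j(r_k+1-j)/(r_k+1)$. Then $\xi_{k,j}$ increases with $j$, and $\theta_1$ is the defect. So the slopes of the preprojectives tend to $1$ from below. Each preprojective contains a stable subrepresentation of at least the same slope: take one of maximal slope and, among those, of minimal dimension. It is indecomposable, hence preprojective. We can therefore choose $N$ stable representations satisfying \eqref{tits}, with distinct slopes $h$, such that
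\[
h>0,\qquad v_{k,1}(h)>\dots>v_{k,r_k}(h)>0.
\]
All these conditions, including stability, are open in $(t,\xi)$. Perturb the parameters so that they become algebraically independent over $\Q$.

Fix one of the $N$ representations, with slope $h$. Its maps are injective, since a kernel would be a subrepresentation with $\theta_h>0$. It is therefore a system of flags in $U$ with $\theta_h(\beta)=0$, and $\theta_h<0$ for the flags induced on every proper nonzero subspace. By the theorem of Totaro and Klyachko \cite{Tot,Kly}, such a system admits a Hermitian inner product for which
\[
\sum_kA_k=h,\qquad A_k=\sum_j(v_{k,j}-v_{k,j+1})\operatorname{proj}_{F_{k,j}}.
\]
The matrix $A_k$ has the eigenvalue $v_{k,j}$ with multiplicity $\ell_{k,j}=\beta_{k,j}-\beta_{k,j-1}$, where $\beta_{k,0}=0$. Its other eigenvalues are zero. Put $\ell_0=\beta_0$. The tuple $(A_k)$ is irreducible, since taking the trace over an invariant subspace would give $\theta_h=0$ there.

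\emph{Rigidity.} This step is Katz's argument \cite{Katz}. Let $A_k'$ be Hermitian matrices with the same spectra and the same sum. Put $\delta_kX=A_k'X-XA_k$ and consider the complex
\[
\operatorname{End}U\xrightarrow{(\delta_k)}\bigoplus_k\operatorname{im}\delta_k\xrightarrow{\ \text{sum}\ }\operatorname{End}U.
\]
Its Euler characteristic is twice the left-hand side of \eqref{tits}, that is, $2$. Each $\delta_k$ is self-adjoint, so the first kernel and the last cokernel have equal dimension. Hence there is a nonzero intertwiner, and by Schur's lemma $(A'_k)$ is unitarily equivalent to $(A_k)$.

For $A'=A$ both of these dimensions equal one, so the complex is exact in the middle. Thus first-order conjugations of the $A_k$ which preserve their sum are simultaneous conjugations.

\emph{The critical point.} For $n\ge\ell_0$, embed $U$ in $\C^n$, and let $H$ and all $M_v$ vanish on $U^\perp$. On $U$ put $H=h$. On the $k$-th arm, put $M_j=h+v_l\min(t_j,t_l)$ on the $v_l$-eigenspace of $A_k$, and $M_j=h$ on its kernel.

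On the $v_l$-eigenspace, $Y_j$ equals $\xi_j-\xi_l>0$ for $l<j$, zero for $l=j$, and $t_j(v_j-v_l)>0$ for $l>j$. It is also positive on the remaining subspaces. The matrix $\Pi_j$ is $-v_j$ times the projection on $\ker Y_j$. So we have a critical point with value $S_\ell$, and (b) holds.

By algebraic independence, any rational linear relation between the values \eqref{values} is an identity of rational functions. Our $N$ values have different poles $\ell_0+\sum\ell_v\kappa_v=0$, so they are independent.

Suppose \eqref{values} equals $S_\ell$. Comparing poles shows that one eigenvalue of $H$ has the vector $\ell$, and that any other has all $\ell_v=0$ and so equals zero. The second sum in \eqref{values} has positive terms, so it is empty. Hence $V_{j+1}=0$ on $\ker Y_j$, and the critical point is determined by the matrices $V_{k,1}$. Rigidity now gives (a).

\emph{Deformations.} For (c), work over $\C[\epsilon]/(\epsilon^2)$. On an arm, let $e_j$ be the spectral idempotent of $M_j$ which lifts the projection on $\ker Y_j$. It is a polynomial in $M_j$. By (b), $Y_je_j=0$ and $\Pi_j=e_j\Pi_je_j$. We claim that $e_j,\dots,e_r$ are orthogonal idempotents commuting with $M_{j-1}$, and that
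\[
V_j=\sum_{l\ge j}e_l\frac{\xi_l-M_{j-1}}{t_l-t_{j-1}}.
\]
Assume this for $j+1$. For $l>j$, the idempotent $e_l$ commutes with $M_j$, hence with $e_j$. Their product is an idempotent which vanishes modulo $\epsilon$, so it is zero. Now $V_j=V_{j+1}-e_j\Pi_je_j$ commutes with all $e_l$, $l\ge j$. On the range of $e_l$ it satisfies $M_j+(t_l-t_j)V_j=\xi_l$, and it vanishes on the complement of these ranges. This proves the claim.

For $j=1$ we obtain $H=\sum_ve_v\kappa_v(\xi_v-H)$, with all $e_v$ commuting with $H$. After an infinitesimal conjugation, all these matrices preserve $U$ and $U^\perp$. On $U^\perp$ the $e_v$ vanish, so $H=0$ there. On $U$ write $H=h+\epsilon H'$. By Schur's lemma $H'$ is a scalar, and the trace of the last equation gives $H'=0$.

Therefore the $V_{k,1}$ are first-order conjugates of the $A_k$ with unchanged sum. By rigidity, a further conjugation makes them undeformed. They determine the $e_v$ and all $M_v$, so (c) holds. Lemma \ref{lem:exp} now gives order at least $N$ for all large $n$.

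\section*{Appendix C}

We prove lemma \ref{lem:five} for the four-cycle. For positive parameters $\kappa_k,\eta_k$, take
\[
S=\sum_{k=1}^4\frac1{\kappa_k}\Tr\Big(\frac{Y_k^2}2-\eta_kY_k\Big)+\Tr AB,\qquad A=Y_1+Y_3,\quad B=Y_2+Y_4.
\]
Since $\Tr AB\ge0$ on the cone, $I$ is analytic for all positive parameters. For small $\kappa_k$, the action is, up to a constant, that of a model on the four-cycle. By lemmas \ref{lem:generic} and \ref{lem:exp}, it suffices to find, for each $N$, positive parameters with $N$ independent simple critical values for all large $n$. We work in the region $(\kappa_1+\kappa_3)(\kappa_2+\kappa_4)>4$.

\emph{Critical values.} Put $y_k(u)=\eta_k-\kappa_ku$. The critical equations are $Y_k^2=y_k(B)Y_k$ for odd $k$ and $Y_k^2=y_k(A)Y_k$ for even $k$. So $Y_1,Y_3$ commute with $B$, and $Y_2,Y_4$ commute with $A$. In particular $[A,B]=0$.

On the eigenspace $B=u$, the matrices $Y_1$ and $Y_3$ are $y_1(u)$ and $y_3(u)$ times orthogonal projections. This eigenspace thus splits into irreducible blocks of dimensions one and two. On a block of dimension two, $A$ has two distinct positive eigenvalues. The same holds with the roles of $A$ and $B$ exchanged.

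The two decompositions give two partial matchings of the list of joint eigenvalues of $(A,B)$, counted with multiplicity. Their union consists of paths and cycles. Along a component, let $u_i$ be the value of the scalar matrix, $A$ or $B$, on the $i$-th block. Let $I_i\subset\{1,3\}$ or $I_i\subset\{2,4\}$ be the set of indices with $Y_k\ne0$ on that block. Taking traces gives
\begin{equation}\label{string}
u_{i-1}+u_{i+1}=\sum_{k\in I_i}y_k(u_i).
\end{equation}
On blocks of dimension two, $I_i$ is alternately $\{1,3\}$ and $\{2,4\}$. Two steps of \eqref{string} then form a hyperbolic affine map of the plane. Its only periodic point is fixed, and there $u_{i-1}=u_{i+1}$. This contradicts the distinctness of eigenvalues in a block, so there are no cycles.

A path through $L$ joint eigenvalues has blocks $0,\dots,L$, and \eqref{string} holds with $u_{-1}=u_{L+1}=0$. Write it as $\mathcal Ju=b$. The matrix $\mathcal J$ is tridiagonal, with off-diagonal entries $1$ and diagonal entries $\sum_{I_i}\kappa_k$, and $b_i=\sum_{I_i}\eta_k$. At a critical point $S=-\frac12\sum(\eta_k/\kappa_k)\Tr Y_k$, so the path contributes
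\begin{equation}\label{contrib}
\frac12\,b\cdot u-\frac12\sum_i\sum_{k\in I_i}\frac{\eta_k^2}{\kappa_k}.
\end{equation}
This is negative unless all $I_i$ are empty.

If $I_0$ is empty, then $u_1=0$, which forces $L\le2$. It follows that $\det\mathcal J$ is a nonzero polynomial, except when $L=2$ and both end sets are empty. In that case $b\cdot u=0$. For algebraically independent parameters, \eqref{contrib} is therefore the value of a rational function determined by the sets $I_i$.

For odd $L$, let $S_L$ be this function for the path with $I_0=\{1\}$ and $I_L=\{2\}$. We show that $S_L$ has a pole shared by no other path. Use the variables $\kappa_1$, $\kappa_2$, $\kappa=\kappa_1+\kappa_3$, $\kappa'=\kappa_2+\kappa_4$, and likewise for $\eta$.

The determinant of a path involves both $\kappa_1$ and $\kappa_2$ only if its end sets are $\{k\}$ and $\{l\}$, with $k$ odd and $l$ even. It then has the form $D_0\kappa_k\kappa_l-D_1\kappa_k-D_2\kappa_l+D_3$ with $D_i\in\mathbb Z[\kappa,\kappa']$. The Desnanot--Jacobi identity gives $D_0D_3-D_1D_2=-1$, so this polynomial is irreducible. Its leading part $\kappa_k\kappa_l(\kappa\kappa')^{(L-1)/2}$ determines the path. Finally, the coefficient of $\eta_1\eta_2$ in $S_L$ is $\pm1/\det\mathcal J$, so the pole is present.

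Consequently the $S_L$ are independent over $\Q$. Moreover, a critical point with value $S_L$ contains this path exactly once. Its other paths contribute zero, so all its remaining joint eigenvalues are $(0,0)$.

\emph{Existence.} For small $\delta>0$, start with
\[
y_1(u)=y_2(u)=1+\delta-\tfrac12(u-1),\qquad y_3(u)=y_4(u)=1-\delta-2(u-1).
\]
For the chosen path, \eqref{string} has the unique solution
\[
u_i=1-\tfrac23\delta\big[(-2)^i+(-2)^{L-i}\big].
\]
Choose $\delta$ so that all $u_i$ and $y_k(u_i)$ are positive for $L=1,3,\dots,2N-1$. The $u_i$ with indices of equal parity are distinct. For $0<i<L$, the numbers
\[
u_{i+1}-y_1(u_i)=\delta\big((-2)^i-1\big),\qquad u_{i-1}-y_1(u_i)=\delta\big((-2)^{L-i}-1\big)
\]
have opposite signs, because $L$ is odd. So both numbers $y_k(u_i)$, $k\in I_i$, lie strictly between $u_{i-1}$ and $u_{i+1}$. These conditions are open, and we perturb to algebraically independent parameters.

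By these inequalities and \eqref{string}, the matrix $\operatorname{diag}(u_{i-1},u_{i+1})$ is a sum of two noncommuting positive rank-one matrices with traces $y_k(u_i)$, $k\in I_i$. In $\C^n$, $n\ge L$, let block $i$ be spanned by the $i$-th and $(i+1)$-th basis vectors. Take the two rank-one matrices as the restrictions of $Y_k$, $k\in I_i$, to this block.

On the first basis vector put $Y_1=u_1$ and $Y_3=0$. On the $L$-th put $Y_2=u_{L-1}$ and $Y_4=0$. Extend all matrices by zero outside $\C^L$. This is a critical point with value $S_L$. Condition (b) holds because the numbers $y_k(u_i)$ and $y_k(0)$ are nonzero.

\emph{Simplicity.} At any critical point with value $S_L$, the nonzero joint eigenvalues are simple, and the blocks are whole eigenspaces of $A$ or $B$. Consider, say, a two-dimensional eigenspace of $B$, with $A$ diagonal. The conditions $\Tr Y_1=y_1(u_i)$ and $\det Y_1=\det(A-Y_1)=0$ determine the diagonal of $Y_1$ and the nonzero product of its off-diagonal entries. The blocks form a path, so a diagonal conjugation removes the remaining freedom. This proves (a).

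For (c), work over $\C[\epsilon]/(\epsilon^2)$. The commutation relations persist. After a conjugation, $A$ and $B$ are therefore diagonal on $\C^L$ and preserve its complement, and the $Y_k$ preserve their blocks. On the complement the $\Pi_k$ are invertible, so the $Y_k$ vanish.

On each block, the matrix $A$ or $B$ which was scalar stays scalar by Schur's lemma. Each corresponding $Y_k$ is $y_k(u_i)$ times an idempotent of unchanged rank. The deformed $u_i$ thus satisfy $\mathcal Ju=b$, and so they are undeformed. The argument for (a) now shows that the deformation is a conjugation. Hence the $N$ values $S_L$ are simple for $n\ge2N-1$, which completes the proof of lemma \ref{lem:five}.

\end{document}
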